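\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,latexsym}
\usepackage[centertags]{amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\om}{\omega}
\newcommand{\vep}{\varepsilon}
\newcommand{\bg}{\bar g}
\newcommand{\bmu}{\bar\mu}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\loc}[1]{\|#1\|_{\mathrm{loc}}}
\newcommand{\pf}{\noindent\textit{Proof}.\; }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{The Range of Random Walk on Supercritical\\ Percolation Clusters}
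\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be the simple random walk on the infinite cluster of supercritical bond percolation on $\Z^d$, and let $R_n$ be the number of distinct sites among $X_0,\dots,X_n$. We find the limit law of $R_n$ for almost every cluster, for all $d\ge2$ and all $p>p_c$. With deterministic constants $\gamma_d$ and $\kappa$, the variables
$$
\frac{R_n-\gamma_dn}{\sqrt n}\ \ (d\ge4),\qquad \frac{R_n-\gamma_3n}{\sqrt{n\log n}}\ \ (d=3),\qquad \frac{\log^2n}{n}\Big(R_n-\frac{\kappa n}{\log n}\Big)\ \ (d=2)
$$
have non-degenerate limits. The first two limits are normal, with an explicit variance for $d=3$. The third is an explicit affine function of the renormalized self-intersection local time of planar Brownian motion. For $d=2$ we also prove strong laws for $R_n$ and for the number of sites visited exactly $k$ times.
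\end{abstract}

\section{Introduction}\label{sec:1}
In 1950, Dvoretzky and Erd\H{o}s \cite{DE} began the study of the number $R_n$ of distinct sites visited in $n$ steps by the simple random walk on $\Z^d$. They found that, almost surely, $R_n/n$ tends to the escape probability if $d\ge3$, and $R_n\log n/n\to\pi$ if $d=2$. The fluctuations were determined by Jain and Orey \cite{JO} for $d\ge5$, by Jain and Pruitt \cite{JP} for $d=3,4$, and by Le Gall \cite{LG} for $d=2$:
\begin{eqnarray}
(R_n-ER_n)/\sqrt n&\Rightarrow&\mathcal N(0,\sigma_d^2),\qquad d\ge4,\label{eq:old4}\\
(R_n-ER_n)/\sqrt{n\log n}&\Rightarrow&\mathcal N(0,\sigma_3^2),\qquad d=3,\label{eq:old3}\\
(R_n-ER_n)\log^2n/n&\Rightarrow&-2\pi^2\Lambda,\qquad\ \ d=2.\label{eq:old2}
\end{eqnarray}
Here $\Lambda$ is the renormalized self-intersection local time of planar Brownian motion. Flatto \cite{Fl} showed that in the plane the number $R_{n,k}$ of sites visited exactly $k$ times is asymptotic to $\pi^2n/\log^2n$ for each $k$.

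It is natural to ask whether this theory survives when the lattice is replaced by a supercritical percolation cluster. The position of the walk on the cluster is well understood: it obeys Gaussian bounds \cite{Ba}, a quenched invariance principle \cite{BB,MP,SS} and a local limit theorem \cite{BH,DG}. Much less is known about its range. To our knowledge no analogue of (\ref{eq:old4})--(\ref{eq:old2}) has been proved in any dimension, and in the plane even the strong law has been missing. The classical proofs cut the path into independent, identically distributed pieces. On a fixed cluster the pieces are neither, and their means fluctuate with the medium.

In this paper we answer the question in all dimensions and throughout the supercritical phase. The three limit laws hold for almost every cluster, with a centering that does not depend on the cluster, and so do the laws of Dvoretzky--Erd\H{o}s and Flatto. The case $d\ge3$ is Theorem \ref{thm:1}, proved in Section \ref{sec:3}. The case $d=2$ is Theorem \ref{thm:2}, proved in Section \ref{sec:4}.

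All these results come from one identity (Lemma \ref{lem:id}), a discrete relative of the Tanaka formula of Rosen \cite{Ro} and Yor \cite{Yor} for Brownian self-intersections. It writes $R_n$ in terms of a boundary term, an additive functional of the medium and a martingale. We control the additive functional by approximating it with functions of finitely many independent edges. We identify the martingale by means of the homogenization estimates of Armstrong, Dario and Gu \cite{AD,Da,DG}.

\section{Main Settings and Results}\label{sec:2}
The letters $C,c$ denote positive constants whose values may change. They may depend on $d$, on $p$ and on the order of the moment being estimated. We write $\jp x=\max(|x|,1)$, $B_r(x)=\{y\in\Z^d:|y-x|\le r\}$ and $B_r=B_r(0)$, where $|\cdot|$ is the Euclidean norm.

Fix $d\ge2$ and $p\in(p_c(d),1]$. Let $\PP$, with expectation $\EE$, be Bernoulli bond percolation on $\Z^d$ with parameter $p$, and let $\cC=\cC(\om)$ be the infinite cluster. Write $x\sim y$ if $\{x,y\}$ is an open edge of $\cC$. Let $\mu(x)$ be the degree of $x$ in $\cC$, with $\mu=0$ off $\cC$, and put
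$$
\theta:=\PP(0\in\cC),\qquad \bmu:=\EE\mu(0).
$$
``Almost all $\om$'' refers to $\PP(\,\cdot\,|\,0\in\cC)$. Under $P^\om_x$, the process $(X_n)$ is the discrete-time simple random walk on $\cC$ started at $x$, and $p_n(x,y):=P_x^\om(X_n=y)/\mu(y)$. By \cite{BB,MP,SS} there is a constant $D>0$ such that, for almost all $\om$, the process $X_{\lfloor nt\rfloor}/\sqrt n$ converges in law under $P_0^\om$ to a Brownian motion with covariance $DI$. Define
$$
\cR_n:=\{X_0,\dots,X_n\},\qquad R_n:=|\cR_n|,
$$
$$
N_n(y):=|\{j\le n:X_j=y\}|,\qquad R_{n,k}:=|\{y:N_n(y)=k\}|.
$$

Let $\Delta u(x):=\sum_{z\sim x}(u(z)-u(x))$. The Green function of $\cC$ solves $-\Delta g(\cdot,y)=1_{\{y\}}$. For $d\ge3$ it is $g=\sum_{n\ge0}p_n$. For $d=2$ it is the unique solution of sublinear growth with $g(y,y)=0$; see \cite{DG}. Its continuum counterpart is
\begin{equation}\label{eq:gbar}
\bg(x):=\left\{\begin{array}{lll}
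-c_2\log|x|,&c_2:=\dfrac1{\pi D\bmu},&d=2,\\[3mm]
c_d|x|^{2-d},&c_d:=\dfrac{\Gamma(d/2-1)}{2\pi^{d/2}D\bmu},&d\ge3,
\end{array}\right.
\end{equation}
with the conventions $\bg(0)=0$ and $\nabla\bg(0)=0$.

For $d\ge3$ let $q(y):=1/g(y,y)$ be the effective conductance from $y\in\cC$ to infinity, and let $q=0$ off $\cC$. Thus $0\le q\le2d$, and $q(y)/\mu(y)$ is the escape probability from $y$. Put $\gamma_d:=\EE q(0)/\bmu$.

\begin{thm}\label{thm:1}
For almost all $\om$ the following limits hold in law under $P_0^\om$.
\begin{itemize}
\item[{\rm(1)}] If $d\ge4$, there is a deterministic $\sigma_d^2\in(0,\infty)$ such that
\begin{equation}\label{eq:main4}
\frac{R_n-\gamma_dn}{\sqrt n}\Rightarrow\mathcal N(0,\sigma_d^2).
\end{equation}
\item[{\rm(2)}] If $d=3$, then
\begin{equation}\label{eq:main3}
\frac{R_n-\gamma_3n}{\sqrt{n\log n}}\Rightarrow\mathcal N(0,\sigma_3^2),\qquad \sigma_3^2:=\frac{(\EE[q(0)^2])^2}{2\pi^2D^3\bmu^4}.
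\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
For $p=1$ the variance in (\ref{eq:main3}) is the classical one, $\gamma_3^4/(2\pi^2D^3)$. For $p<1$ that expression is too small, even with the escape rate and diffusivity of the cluster substituted. Indeed, the Cauchy--Schwarz inequality gives $\sigma_3^2\ge\theta^{-2}\gamma_3^4/(2\pi^2D^3)$.
\end{rem}

Now let $d=2$. By \cite[Theorem 2]{DG}, the limit $K(y):=\lim_{|x|\to\infty}(g(x,y)-\bg(x-y))$ exists for $y\in\cC$ and has moments of all orders. Put $\bar K:=\EE[K(0)\,|\,0\in\cC]$. Let $W$ be a standard planar Brownian motion, let $\varphi$ be a smooth radial probability density supported in the unit disc, and let $\varphi_\vep(x)=\vep^{-2}\varphi(x/\vep)$. By Varadhan's renormalization (see \cite[Chapter 2]{Chen}), the limit
\begin{equation}\label{eq:Lambda}
\Lambda:=\lim_{\vep\to0}\iint_{0\le s<t\le1}\big(\varphi_\vep(W_t-W_s)-E\varphi_\vep(W_t-W_s)\big)\,\rmd s\,\rmd t
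\end{equation}
exists in $L^2$. With $\gamma_{\rm E}$ denoting Euler's constant, put
$$
\kappa:=2\pi D\theta,\qquad b:=1+\gamma_{\rm E}-\log(2D)+2\pi D\bmu\bar K.
$$

\begin{thm}\label{thm:2}
Let $d=2$. For almost all $\om$:
\begin{itemize}
\item[{\rm(1)}] $P_0^\om$-almost surely, for every $k\ge1$,
\begin{equation}\label{eq:slln}
\lim_{n\to\infty}\frac{\log n}{n}R_n=\kappa,\qquad
\lim_{n\to\infty}\frac{\log^2n}{n}R_{n,k}=4\pi^2D^2\bmu\,\EE\Big[\frac1{\mu(0)};\,0\in\cC\Big];
\end{equation}
\item[{\rm(2)}] in law under $P_0^\om$,
\begin{equation}\label{eq:main2}
\frac{\log^2n}{n}\Big(R_n-\frac{\kappa n}{\log n}\Big)\Rightarrow\kappa\,(b-2\pi\Lambda).
\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
For $p=1$ we have $D=1/2$, $\theta=1$ and $\bmu=4$. The limits in (\ref{eq:slln}) are then $\pi$ and $\pi^2$, and the random part of the limit in (\ref{eq:main2}) is $-2\pi^2\Lambda$, in agreement with \cite{DE,Fl,LG}.
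\end{rem}

The closest earlier results are the following. For $d\ge3$ the law $R_n/n\to\gamma_d$ is a standard consequence of the ergodic theorem. Rau \cite{Rau} found the order $n^{d/(d+2)}$ of the logarithmic Laplace transform of $R_n$ on the cluster. Okamura \cite{Ok1,Ok2} proved laws of large numbers, with possibly different upper and lower constants, on graphs satisfying conditions that are uniform in the starting point. He also constructed a recurrent graph with Gaussian heat kernel bounds on which $R_n\log n/n$ oscillates between two positive constants \cite[Theorem 1.8]{Ok2}. So such bounds alone do not imply even the first limit in (\ref{eq:slln}).

\section{Proof of Theorem \ref{thm:1}}\label{sec:3}
Everything up to the end of Subsection \ref{sec:3.2} is valid for all $d\ge2$ and will be used again in Section \ref{sec:4}.

Let $\tau_x$ be the shift that moves $x$ to the origin. A function $u$ of $\om$ is identified with the stationary field $u(x)=u(\tau_x\om)$. Let $\bP$, with expectation $\bE$, be the law under which $\om$ has distribution $\bmu^{-1}\mu(0)\,\rmd\PP$ and $X$ has conditional law $P_0^\om$. Put $\om_k:=\tau_{X_k}\om$ and $\cF_k:=\sigma(\om,X_0,\dots,X_k)$. Under $\bP$ the chain $(\om_k)$ is reversible, and the sequence $(\om_k,X_{k+1}-X_k)$ is stationary and ergodic \cite{BB}. Reversibility also gives
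\begin{equation}\label{eq:rev}
\big(\om_k,(X_{k-j}-X_k)_{0\le j\le k}\big)\ \stackrel{\rm law}{=}\ \big(\om,(X_j)_{0\le j\le k}\big).
\end{equation}
An event holds $\bP$-a.s. exactly when it holds $P_0^\om$-a.s. for almost all $\om$. We write $\|\cdot\|_\ell$ for the norm of $L^\ell(\bP)$ and $\|\cdot\|_{L^\ell}$ for that of $L^\ell(\PP)$.

For $u:\cC\to\R$ put $|\nabla u|(x):=\sum_{z\sim x}|u(z)-u(x)|$, which is $0$ off $\cC$. Let $[u]_x$ be the standard deviation of $u$ at a uniformly chosen neighbour of $x$. It is a seminorm, and $[u]_x\le|\nabla u|(x)$. Our martingales have increments $u_k(X_{k+1})-\bE[u_k(X_{k+1})|\cF_k]$, where $u_k$ is $\cF_k$-measurable. Such an increment has conditional variance $s_k^2$, where $s_k=[u_k]_{X_k}$, and modulus at most $\sqrt{2d}\,s_k$. Suppose that $\bP$-a.s.
\begin{equation}\label{eq:mclt}
a_n^{-2}\sum_{k<n}s_k^2\to\sigma^2\qquad\hbox{and}\qquad a_n^{-1}\max_{k<n}s_k\to0,
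\end{equation}
with $a_n$ and $\sigma$ deterministic. Then by \cite[Corollary 3.1]{HH}, for almost all $\om$ the martingale divided by $a_n$ converges in law under $P_0^\om$ to $\mathcal N(0,\sigma^2)$.

Almost sure limits will come from the subsequence argument of \cite{DE}; see \cite{CXY} and \cite[Section 3]{WX} for versions with a logarithmic variance condition.

\begin{lem}\label{lem:sub}
Let $S_n\ge0$ be non-decreasing, let $a_n=n(\log n)^\alpha$ with $\alpha\in\R$, and let $Z_n\to z$ almost surely. If $\bP(|S_n/a_n-Z_n|>\vep)=O((\log n)^{-3/2})$ for each $\vep>0$, then $S_n/a_n\to z$ almost surely.
\end{lem}
\pf By the Borel--Cantelli lemma the limit holds along $n=\lfloor(1+\delta)^i\rfloor$. Interpolate by monotonicity and let $\delta\to0$. \qed

The next identity is our main tool. (Martingales built from the Green function are also used in \cite{Si}, to relate the range and the local times of an excited walk.)

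\begin{lem}\label{lem:id}
Let $w_k:\cC\to\R$ be $\cF_k$-measurable. Suppose that $w_0$ vanishes off $X_0$ and that $w_{k+1}-w_k$ vanishes off $X_{k+1}$. Put
$$
U_k(x):=\sum_yw_k(y)\big(g(x,y)-g(y,y)\big),\qquad M_n:=\sum_{k<n}\big(U_k(X_{k+1})-\bE[U_k(X_{k+1})|\cF_k]\big).
$$
Then
\begin{equation}\label{eq:id}
\sum_yw_n(y)\big(g(y,y)-g(X_n,y)\big)=\sum_{k<n}\frac{w_k(X_k)}{\mu(X_k)}-M_n .
\end{equation}
\end{lem}
\pf The hypotheses give $U_0(X_0)=0$ and $U_{k+1}(X_{k+1})=U_k(X_{k+1})$. Since $-\Delta U_k=w_k$, we have $\bE[U_k(X_{k+1})|\cF_k]=U_k(X_k)-w_k(X_k)/\mu(X_k)$. Summing over $k<n$ gives (\ref{eq:id}). \qed

\subsection{Some facts on the infinite cluster}\label{sec:3.1}
The letter $\Xi$ denotes a function of $\om$ which is at least $1$ and has $\PP$-moments of all orders. Like $C$, it may change from line to line. A union bound gives
\begin{equation}\label{eq:Xi}
\Xi(x)\le\Xi'\jp x^{1/8}\quad\hbox{for all }x\in\Z^d,
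\end{equation}
where $\Xi'$ is a variable of the same kind. Let $x^*$ be the point of $\cC$ nearest to $x\in\Z^d$, with ties broken lexicographically. For $d\ge3$ set $K=0$.

\begin{prop}\label{prop:facts}
The following hold almost surely; in {\rm(c)} and {\rm(d)} assume $0\in\cC$.
\begin{itemize}
\item[{\rm(a)}] (See \cite{Ba} and \cite[Sections 2 and 5]{BH}.) There is a variable $S$ with all moments such that, for $x,y\in\cC$ and $n\ge S(x)$,
$$
p_n(x,y)\le Cn^{-d/2}e^{-c|x-y|^2/n},\qquad p_n(x,x)+p_{n+1}(x,x)\ge cn^{-d/2}.
$$
\item[{\rm(b)}] (See \cite[Theorem 2]{DG}.) If $x,y\in\cC$ and $|x-y|\ge\Xi(y)$, then
$$
|g(x,y)-\bg(x-y)-K(y)|\le C|x-y|^{9/8-d}.
$$
\item[{\rm(c)}] (See \cite{BB} and \cite[Theorem 1]{Da}.) There is a harmonic function $Y:\cC\to\R^d$ with stationary increments such that $Y(0)=0$, $|Y(x)-x|\le\Xi\jp x^{1/8}$ and $\bE[Y(X_1)Y(X_1)^{\sf T}]=DI$.
\item[{\rm(d)}] (See \cite[Theorem 2]{AD} with $k=0$.) If $r\ge1$ and $\Delta u=0$ on $\cC\cap B_r$, then $|\nabla u|(0)\le\Xi r^{-1}\max_{\cC\cap B_{r+1}}|u|$.
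\item[{\rm(e)}] (See \cite{AP} and \cite[Chapters 7 and 8]{Gr}.) For each unit vector $e$, the points $0^*$ and $e^*$ are joined by an open path inside $B_\Xi$. Moreover $\PP(0\leftrightarrow B_r^c,\ 0\notin\cC)$ decays faster than any power of $r$.
\end{itemize}
\end{prop}
The constants in \cite{DG} are written in terms of $\bar\sigma^2\theta$, where $\bar\sigma^2$ is the diffusivity of the variable speed walk. That walk jumps at mean rate $\bmu/\theta$, so $\bar\sigma^2\theta=D\bmu$, in agreement with (\ref{eq:gbar}). Note also that (a) gives $\|X_n\|_\ell\le C\sqrt n$.

The gradient estimate below is a form of \cite[Proposition 2.6]{BCD}. We include the short proof.

\begin{lem}\label{lem:green}
For $x,y\in\cC$ and $e\sim0$,
\begin{eqnarray}
|g(x,y)-\bg(x-y)-K(y)|&\le&\Xi(y)\jp{x-y}^{9/8-d},\label{eq:g0}\\
|g(e,y)-g(0,y)-Y(e)\cdot\nabla\bg(-y)|&\le&\Xi\jp y^{3/4-d},\label{eq:g1}\\
|g(e,y)-g(0,y)|&\le&\Xi\jp y^{1-d}.\label{eq:g2}
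\end{eqnarray}
\end{lem}
\pf For (\ref{eq:g0}) it suffices, by (b), to bound $g(\cdot,y)$ on $B_{\Xi(y)}(y)$ by a variable with all moments. If $d\ge3$, then $0\le g(x,y)\le g(y,y)\le S(y)+C$ by (a). If $d=2$, use the maximum principle in this ball punctured at $y$, together with $g(y,y)=0$ and (b) on the outer boundary.

For $|y|<16$, (\ref{eq:g1}) follows from (\ref{eq:g0}). For $|y|\ge16$ put $\rho=|y|^{1/2}$ and
$$
u(z):=g(z,y)-K(y)-\bg(-y)-Y(z)\cdot\nabla\bg(-y).
$$
This function is harmonic on $\cC\cap B_\rho$. By (\ref{eq:g0}), Taylor's formula, (c) and (\ref{eq:Xi}), on $\cC\cap B_{\rho+1}$ we have
$$
|u|\le C\Xi(y)|y|^{9/8-d}+C\rho^2|y|^{-d}+\Xi\rho^{1/8}|y|^{1-d}\le\Xi|y|^{5/4-d}.
$$
Now (d) gives (\ref{eq:g1}), and (\ref{eq:g2}) follows. \qed

\subsection{Estimating additive functionals}\label{sec:3.2}
Call a function of $\om$ \textit{$r$-local} if it depends only on the edges inside $B_r$. Define
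$$
\loc v:=\inf\Big\{\sum_jr_j\|v_j\|_{L^4}:\ v=\sum_jv_j,\ \ v_j\hbox{ is $r_j$-local},\ r_j\ge1\Big\}.
$$
Approximating $\{0\in\cC\}$ by the events $\{0\leftrightarrow B_{2^j}^c\}$ and using (e), we see that $\loc{1_\cC}$ and $\loc\mu$ are finite. Consequently
\begin{equation}\label{eq:locprod}
\loc{\mu\phi}\le Cr\|\phi\|_{L^\infty}\quad\hbox{for every $r$-local $\phi$, $r\ge1$}.
\end{equation}

A function $u$ on $\cC$ extends to $\Z^d$ by $\tilde u(x):=u(x^*)$. Let $\partial_i$ denote the forward differences on $\Z^d$. By (e), $|\partial_i\tilde u(0)|\le\sum_z|\nabla u|(z)1_{\{\Xi\ge|z|\}}$. Since $\sum_z\PP(\Xi\ge|z|)^{1/4}<\infty$, H\"older's inequality gives
\begin{equation}\label{eq:ext}
\|\partial_i\tilde u\|_{L^{4/3}}\le C\|\nabla u\|_{L^2},\qquad\|\tilde u\|_{L^{4/3}}\le C\|u1_\cC\|_{L^2}.
\end{equation}
The first bound holds whenever $u$ has stationary increments. The second is proved in the same way and holds when $u$ is stationary.

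\begin{lem}\label{lem:mix}
Let $v$ vanish off $\{0\in\cC\}$, with $\EE v=0$ and $\loc v<\infty$. For $0<\lambda\le1$ put $I_\lambda=1$ if $d\ge3$ and $I_\lambda=\log(2/\lambda)$ if $d=2$. Then, for every stationary square integrable $u$,
\begin{equation}\label{eq:H-1}
|\EE[vu]|\le C\sqrt{I_\lambda}\,\loc v\big(\|\nabla u\|_{L^2}+\sqrt\lambda\,\|u1_\cC\|_{L^2}\big).
\end{equation}
Moreover
\begin{equation}\label{eq:var}
\Big\|\sum_{k<n}\frac{v(X_k)}{\mu(X_k)}\Big\|_2^2\le CnI_{1/n}\loc v^2 .
\end{equation}
\end{lem}
\pf Let $G$ be the Green function of $\lambda-\Delta_{\Z^d}$ on the full lattice. It satisfies the standard bound
$$
\sqrt\lambda\,G(y)+|\partial_iG(y)|\le C\jp y^{1-d}e^{-c\sqrt\lambda|y|}.
$$
Let $a$ be one of the kernels $\sqrt\lambda\,G$, $\partial_iG$, and let $v'$ be centred and $r$-local. Split the convolution $(a*v')(0)$ into sums over cubes $Q$ of side $\lceil r\rceil$. These sums fall into a bounded number of families of independent centred variables. The Marcinkiewicz--Zygmund inequality gives
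$$
\|a*v'\|_{L^4}^2\le C\|v'\|_{L^4}^2\sum_Q\Big(\sum_{y\in Q}|a(y)|\Big)^2\le Cr^2\|v'\|_{L^4}^2\sum_z\jp z^{2-2d}e^{-c\sqrt\lambda|z|}.
$$
The last sum is at most $CI_\lambda$. Applying this to the terms of $v=\sum_j(v_j-\EE v_j)$, we get $\|a*v\|_{L^4}\le C\sqrt{I_\lambda}\loc v$. Now $v=(\lambda-\Delta_{\Z^d})(G*v)$, so by stationarity
$$
\EE[vu]=\EE[v\tilde u]=\lambda\EE[(G*v)\tilde u]+\sum_i\EE[(\partial_iG*v)\,\partial_i\tilde u].
$$
H\"older's inequality and (\ref{eq:ext}) give (\ref{eq:H-1}).

For (\ref{eq:var}) we use the resolvent argument of \cite{KV}. Let $\Pi$ be the transition operator of $(\om_k)$. Put $f=v/\mu$, $\lambda=1/n$ and $u=(\lambda+1-\Pi)^{-1}f$. For $x\in[-1,1]$ we have $\sum_{j,k<n}x^{|j-k|}\le3n/(\lambda+1-x)$. By the spectral theorem the left side of (\ref{eq:var}) is therefore at most $3n\bE[fu]$. Moreover
$$
\bmu^{-1}\EE[vu]=\bE[fu]=\bE[u\,(\lambda+1-\Pi)u]\ge c\big(\|\nabla u\|_{L^2}^2+\lambda\|u1_\cC\|_{L^2}^2\big).
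$$
Together with (\ref{eq:H-1}), this gives $\bE[fu]\le CI_\lambda\loc v^2$. \qed

\subsection{Reducing $R_n$ to a martingale}\label{sec:3.3}
For the rest of this section $d\ge3$. Let $T_y$ be the hitting time of $y$, and put
$$
h_y(x):=P_x^\om(T_y<\infty)=q(y)g(x,y).
$$
Lemma \ref{lem:id} with $w_k=q1_{\cR_k}$ gives
\begin{equation}\label{eq:dec}
R_n=A_n+\sum_{k<n}\frac{q(X_k)}{\mu(X_k)}-M_n,\qquad A_n:=\sum_{y\in\cR_n}h_y(X_n).
\end{equation}
Here $U_k$ equals $\sum_{y\in\cR_k}h_y$ up to an additive constant. We have $h_{X_k}(X_n)\le1$ and $\bE[h_{X_k}(X_n)|\cF_k]\le2d\sum_{i\ge n-k}p_i(X_k,X_k)$. So (a) and (\ref{eq:Xi}) give
\begin{equation}\label{eq:An}
E_0^\om A_n\le\Xi n^{1/8}+C\sum_{j=1}^nj^{1-d/2}.
\end{equation}
This is $O(\sqrt n)$ for $d=3$ and $o(\sqrt n)$ for $d\ge4$.

To apply Lemma \ref{lem:mix} we must approximate $q$ by local functions. The conductance from $0$ to $B_r^c$ differs from $q$ by about $r^{2-d}$, which is too much when $d=3$. We therefore correct it by the homogenized resistance of the exterior of the ball.

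\begin{lem}\label{lem:q}
We have $\loc q<\infty$ and $|\mathrm{Cov}_\PP(q(0)^2,q(z)^2)|\le C\jp z^{-15/8}$.
\end{lem}
\pf Let $g_B$ be the Green function of the walk killed on leaving $B$. Define an $(r+1)$-local function by
$$
q_r:=\big(g_{B_r}(0,0)+c_dr^{2-d}\big)^{-1}\ \hbox{ on }\{0\leftrightarrow B_r^c\},\qquad q_r:=0\ \hbox{ otherwise}.
$$
If $0\in\cC$, then $g(0,0)-g_{B_r}(0,0)$ is the mean of $g(\cdot,0)$ at the exit point from $B_r$. By (\ref{eq:g0}) it equals $c_dr^{2-d}+O(\Xi r^{-15/8})$. Since $q,q_r\le2d$, this and (e) give $\|q-q_r\|_{L^4}\le Cr^{-15/8}$. Telescoping over $r=2^j$ proves the first claim. Taking $r=|z|/3$, for large $|z|$, proves the second. \qed

\begin{lem}\label{lem:Phi}
There is a function $\Phi$ on $\cC$, with $\Phi(0)=0$ and stationary square integrable increments along edges, such that $-\Delta\Phi=q-\gamma_d\mu$. For almost all $\om$, $\Phi(X_n)/\sqrt n\to0$ in $P_0^\om$-probability.
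\end{lem}
\pf Put $v=q-\gamma_d\mu$. Letting $\lambda\to0$ in (\ref{eq:H-1}) gives $|\EE[vu]|\le C\|\nabla u\|_{L^2}$ for bounded stationary $u$. By the Riesz theorem, the $L^2$-closure of the gradients of such functions contains an edge field $\xi$ with
$$
\frac12\,\EE\sum_{e\sim0}\xi(0,e)\big(u(e)-u(0)\big)=\EE[vu]\quad\hbox{for all bounded stationary }u.
$$
The field $\xi$ is antisymmetric and sums to zero along closed paths, so $\xi(x,z)=\Phi(z)-\Phi(x)$ for some $\Phi$. By stationarity the left side equals $-\EE[u\Delta\Phi]$. Hence $-\Delta\Phi=v$.

Given $\delta>0$, choose a bounded stationary $u$ such that $\Theta=\Phi-u$ satisfies $\|\nabla\Theta\|_{L^2}\le\delta$. Join $0$ to each $x\in B_r$ by a lattice path that follows the segment $[0,x]$. At most $Cr^d\jp z^{1-d}$ of these paths pass through a given $z$. Therefore
$$
r^{-d-1}\sum_{x\in B_r}|\tilde\Theta(x)-\tilde\Theta(0)|\le\frac Cr\sum_{z\in B_{r+d}}\jp z^{1-d}\sum_i|\partial_i\tilde\Theta(z)|.
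$$
By the spatial ergodic theorem, summation by parts and (\ref{eq:ext}), the right side has upper limit at most $C\delta$. Hence $\sum_{x\in\cC\cap B_r}|\Phi(x)|=o(r^{d+1})$ almost surely. By (a), $E_0^\om[|\Phi(X_n)|;|X_n|\le T\sqrt n]=o(\sqrt n)$ for each fixed $T$. Since $X_n/\sqrt n$ is tight, the claim follows. \qed

Let $M'$ be the martingale with increments $\Phi(X_{k+1})-\bE[\Phi(X_{k+1})|\cF_k]$. Then (\ref{eq:dec}) becomes
\begin{equation}\label{eq:dec2}
R_n-\gamma_dn=A_n-\Phi(X_n)+M_n'-M_n.
\end{equation}
By (\ref{eq:An}) and Lemma \ref{lem:Phi}, the first two terms are negligible in both parts of Theorem \ref{thm:1}. For $M_n$ we need the following bounds.

\begin{lem}\label{lem:occ}
For every $\ell$ and all $n\ge m\ge1$,
$$
\Big\|\sum_{j\ge0}\jp{X_j}^{-9/4}\Big\|_\ell\le C,\qquad
\Big\|\sum_{j\ge m}\jp{X_j}^{-2}1_{\{|X_j|\le\sqrt m\}}\Big\|_\ell\le C,
$$
$$
\Big\|\sum_{j=m}^n\jp{X_j}^{-2}\Big\|_\ell\le C\Big(1+\log\frac nm\Big).
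$$
\end{lem}
\pf For $\rho\ge1$ let $\Upsilon(\rho,m)=|\{j\ge m:X_j\in B_\rho\}|$. By (a) and (\ref{eq:Xi}), $E_x^\om\Upsilon(\rho,0)\le S(x)+C\rho^2\le\Xi\rho^2$ for $x\in\cC\cap B_\rho$. If $\rho\le\sqrt m$, then also $E_0^\om\Upsilon(\rho,m)\le\Xi\rho^dm^{1-d/2}\le\Xi\rho^3/\sqrt m$. For integer $\ell$ the Markov property gives
$$
E_0^\om\Upsilon(\rho,m)^\ell\le\ell!\,(\Xi\rho^2)^{\ell-1}E_0^\om\Upsilon(\rho,m).
$$
Thus $\|\Upsilon(\rho,0)\|_\ell\le C\rho^2$, and $\|\Upsilon(\rho,m)\|_\ell\le C\rho^2(\rho/\sqrt m)^{1/\ell}$ for $\rho\le\sqrt m$. Summing over dyadic $\rho$ gives the first two bounds. The second implies $\|\sum_{j=m}^{2m}\jp{X_j}^{-2}\|_\ell\le C$, and the third follows. \qed

\subsection{Proof of Eq. (\ref{eq:main4})}
Let $d\ge4$. Extend the path to negative times by a second walk from $0$, conditionally independent of the first given $\om$. By (\ref{eq:rev}) this yields the two-sided stationary ergodic extension of $(\om_k,X_{k+1}-X_k)$. Put
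$$
s_k:=\Big[\Phi-\sum_{y\in\cR_k}h_y\Big]_{X_k},\qquad
\hat s_k:=\Big[\Phi-\sum_{y\in\{X_j:\,j\le k\}}\big(h_y-h_y(X_k)\big)\Big]_{X_k},
$$
where the second sum includes the negative times. Put also
$$
\eta_k^J:=\Xi(X_k)\sum_{j\le k-J}\jp{X_k-X_j}^{1-d}.
$$
Since $d-1>9/4$, Lemma \ref{lem:occ} shows that $\eta_0^0\in L^2$ and that $\|\eta_0^J\|_2\to0$ as $J\to\infty$. By (\ref{eq:g2}), with a suitable $\Xi$, the sequence $\hat s_k$ is well defined, stationary and square integrable, and $|s_k-\hat s_k|\le\eta_k^J$ for $k\ge J$. Apply the ergodic theorem to $\hat s_k^2$ and $(\eta_k^J)^2$, and let $J\to\infty$. This gives
$$
\frac1n\sum_{k<n}s_k^2\to\sigma_d^2:=\bE\hat s_0^2\qquad\bP\hbox{-a.s.}
$$
The convergence of these averages also forces $\max_{k<n}s_k=o(\sqrt n)$. So (\ref{eq:mclt}) holds for $M'-M$, and (\ref{eq:main4}) follows from (\ref{eq:dec2}).

It remains to show that $\sigma_d>0$. Write $\cR_\infty=\{X_j:j\ge0\}$. If $\sigma_d=0$, then $\bP$-a.s. the function $\Phi-\sum_{y\in\cR_\infty}(h_y-h_y(0))$ is constant on the neighbours of $0$. By transience, $h_x(z)h_z(x)<1$ whenever $x\sim z$. By stationarity, with positive probability there is therefore an $e\sim0$ with $h_e(0)<1$. For such $\om$ the paths avoiding $e$ have positive probability. Prefixing the loop $0,e,0$ to such a path adds exactly the point $e$ to its range, and the law of the prefixed path is absolutely continuous with respect to $P_0^\om$. Subtracting the two functions, we find that $h_e$ is constant on the neighbours of $0$. The constant is $h_e(e)=1$. Since $h_e$ is harmonic at $0$, we get $h_e(0)=1$, a contradiction. \qed

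\subsection{Estimating $\bE s_k^2$ for $d=3$}
Let $d=3$. By the ergodic theorem, $M'$ satisfies (\ref{eq:mclt}) with $a_n=\sqrt n$, so it is negligible in (\ref{eq:main3}). Only $M$ remains, and from now on
$$
s_k:=\Big[\sum_{y\in\cR_k}h_y\Big]_{X_k}.
$$
By (\ref{eq:rev}), (\ref{eq:g2}) and Lemma \ref{lem:occ},
\begin{equation}\label{eq:crude}
\|s_k\|_\ell\le C\log(k+2)\quad\hbox{for every }\ell.
\end{equation}

\begin{lem}\label{lem:mean}
As $k\to\infty$, $\bE s_k^2=(\sigma_3^2+o(1))\log k$.
\end{lem}
\pf Put $r=\sqrt k$, $Q_2=\EE[q(0)^2]$, $\hat y=y/|y|$, and
$$
a:=\frac1{\mu(0)}\sum_{e\sim0}Y(e)Y(e)^{\sf T},\qquad V:=\sum_{y\in\cR_\infty\cap B_r}q(y)\nabla\bg(y).
$$
By (c), $\bE a=DI$ and $[Y\cdot V]_0^2=V\cdot aV$. By (\ref{eq:rev}), $s_k$ has the law of $[\sum_{y\in\cR_k}h_y]_0$. By (\ref{eq:g1}), this variable differs from $(V\cdot aV)^{1/2}$ by at most
$$
\Xi\Big(\sum_{j\ge0}\jp{X_j}^{-9/4}+(k+1)r^{-2}+\sum_{j>k}\jp{X_j}^{-2}1_{\{|X_j|\le r\}}\Big).
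$$
By Lemma \ref{lem:occ} this is bounded in $L^2$, so it suffices to evaluate $\bE[V\cdot aV]$.

Apply the strong Markov property at $T_y\wedge T_z$. It gives, for all $y,z\in\cC$ (including $y=z$),
$$
P_0^\om(y,z\in\cR_\infty)=h_y(0)h_z(y)+h_z(0)h_y(z)-P_0^\om(T_y\wedge T_z<\infty)\,h_y(z)h_z(y).
$$
By (\ref{eq:g0}), the last term contributes at most $C\sum_{y,z}\jp y^{-3}\jp z^{-2}\jp{y-z}^{-2}<\infty$ to $\bE[V\cdot aV]$. Hence
\begin{equation}\label{eq:two}
\bE[V\cdot aV]=2\sum_{y\in B_r}\bE\big[q(y)^2g(0,y)\,\nabla\bg(y)\cdot a\Psi(y)\big]+O(1),
\end{equation}
where $\Psi(y):=\sum_{z\in B_r}q(z)^2g(y,z)\nabla\bg(z)$, and terms with points off $\cC$ are zero.

We simplify $\Psi(y)$, for $0\ne y\in\cC\cap B_r$, in three steps. First replace $g(y,z)$ by $\bg(y-z)$. By (\ref{eq:g0}) the error in $L^2$ is at most $C\sum_z\jp{y-z}^{-15/8}\jp z^{-2}\le C|y|^{-7/8}$.

Next replace $q(z)^2$ by $Q_2$. Let $f(z)=\jp{y-z}^{-1}\jp z^{-2}$. By Lemma \ref{lem:q} and Young's inequality, the mean square error is at most
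$$
C\sum_{z,z'}f(z)f(z')\jp{z-z'}^{-15/8}\le C\|f\|_{\ell^{6/5}(\Z^3)}^2\,\big\|\jp\cdot^{-15/8}\big\|_{\ell^3(\Z^3)}\le C|y|^{-1}.
$$

Finally replace the sum over $z$ by an integral, at a cost $O(|y|^{-1}\log(2|y|))$. The Newtonian potential of the density $\hat z$ on a sphere is
$$
\int_{|z|=\rho}\frac{\hat z}{|y-z|}\,\rmd S(z)=\frac{4\pi}3\,\rho^2\,\frac{\min(\rho,|y|)}{\max(\rho,|y|)^2}\,\hat y .
$$
Integrating in $\rho$ gives $\int_{|z|\le r}\bg(y-z)\nabla\bg(z)\,\rmd z=-2\pi c_3^2(\hat y-2y/(3r))$. Altogether,
$$
\big\|\big(\Psi(y)+2\pi c_3^2Q_2\,\hat y\big)1_{\{y\in\cC\}}\big\|_2\le C\big(|y|^{-1/2}+|y|/r\big).
$$

Insert this and (\ref{eq:g0}) in (\ref{eq:two}). The errors add up to $O(1)$, and
$$
\bE[V\cdot aV]=4\pi c_3^4Q_2\sum_{0<|y|\le r}|y|^{-3}\,\bE\big[q(y)^2\,\hat y\cdot a\hat y\big]+O(1).
$$
The shifts are mixing under $\PP$, so $\bE[q(y)^2a]\to Q_2DI$ as $|y|\to\infty$. The right side is therefore $(16\pi^2c_3^4DQ_2^2+o(1))\log r$. Since $c_3=1/(2\pi D\bmu)$ and $r=\sqrt k$, this is the claim. \qed

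\subsection{Proof of Eq. (\ref{eq:main3})}
We check (\ref{eq:mclt}) for $M$ with $a_n^2=n\log n$. By (\ref{eq:crude}) and the Borel--Cantelli lemma, $s_k\le k^{1/4}$ for all large $k$, which gives the second condition. For the first we replace $s_k$ by a bounded local functional.

Let $n$ be large, $m=\lfloor n/\log^{10}n\rfloor$ and $r=\sqrt m\log n$. For $k\ge m$ let $\cR'=\{X_{k-m},\dots,X_k\}$ and $B=B_r(X_k)$. Let $h_y^B(x)$ be the probability that the walk from $x$ hits $y$ before leaving $B$. Put
$$
s_k':=\Big[\sum_{y\in\cR'}h_y^B\Big]_{X_k},\qquad \mathcal E_k:=\{\cR'\subset B_{r/2}(X_k)\},\qquad F_k:=(s_k'\wedge\log^2n)^2\,1_{\mathcal E_k}.
$$
We claim that
\begin{equation}\label{eq:local}
\|s_k-\sqrt{F_k}\|_4\le C\log\log n,\qquad m\le k\le n.
\end{equation}

To see this, translate $X_k$ to the origin and let $y\in\cC\cap B_{r/2}$. The function $u_y=g(\cdot,y)-g_B(\cdot,y)$ is harmonic in $B$ and equals $g(\cdot,y)$ outside $B$. So $0\le u_y\le\Xi/r$ by (\ref{eq:g0}) and (\ref{eq:Xi}), and $|\nabla u_y|(0)\le\Xi r^{-2}$ by (d). With $q_B(y)=1/g_B(y,y)\le2d$ we have
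$$
h_y^B-h_y=(q_B(y)-q(y))\,g(\cdot,y)-q_B(y)u_y,\qquad 0\le q_B(y)-q(y)\le\Xi/r.
$$
By (\ref{eq:g2}), on $\mathcal E_k$ the replacement of $h_y$ by $h_y^B$ for all $y\in\cR'$ costs at most
$$
\Xi r^{-1}\sum_{y\in B_r}\jp y^{-2}+\Xi(m+1)r^{-2}\le\Xi.
$$
Undoing the translation, we find that on $\mathcal E_k$
$$
|s_k-s_k'|\le\Xi(X_k)\Big(1+\sum_{0\le j<k-m}\jp{X_k-X_j}^{-2}\Big).
$$
By (\ref{eq:rev}) and Lemma \ref{lem:occ}, the right side has $L^4$-norm $O(\log(n/m))=O(\log\log n)$. The truncation at $\log^2n$ adds at most $s_k^2/\log^2n$, which is bounded in $L^4$ by (\ref{eq:crude}). Finally, (\ref{eq:rev}) and (a) give $\bP(\mathcal E_k^c)\le Cne^{-c\log^2n}+\bP(S>r/2)=O(1/n)$, so $\|s_k1_{\mathcal E_k^c}\|_4\le C$. This proves (\ref{eq:local}).

The sequence $(F_k)_{k\ge m}$ is stationary. By (\ref{eq:local}) with $k=m$ and Lemma \ref{lem:mean},
$$
\bE F_k=(\sigma_3^2+o(1))\log n.
$$
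Also $\bE[F_k|\cF_{k-m}]=\phi(\om_{k-m})$ for a $2r$-local function $\phi$ with $0\le\phi\le\log^4n$. The variables $F_k-\phi(\om_{k-m})$ are orthogonal when their indices differ by at least $m$. For the sum of the $\phi(\om_{k-m})$ we use (\ref{eq:var}) and (\ref{eq:locprod}) with $v=\mu(\phi-\bE\phi)$. Together these give
\begin{equation}\label{eq:varF}
\mathrm{Var}_{\bP}\Big(\sum_{k=m}^{n-1}F_k\Big)\le Cn(m+r^2)\log^8n\le Cn^2.
\end{equation}
Use the triangle inequality in $\R^n$, with (\ref{eq:crude}) for $k<m$ and (\ref{eq:local}) for $k\ge m$. This gives
$$
\Big\|\Big(\sum_{k<n}s_k^2\Big)^{1/2}-\Big(\sum_{k=m}^{n-1}F_k\Big)^{1/2}\Big\|_4\le C\sqrt n\,\log\log n.
$$
By this bound, (\ref{eq:varF}) and Markov's inequality, for each $\vep>0$
$$
\bP\Big(\Big|\frac1{n\log n}\sum_{k<n}s_k^2-\sigma_3^2\Big|>\vep\Big)=O\Big(\frac{(\log\log n)^4}{\log^2n}\Big).
$$
Lemma \ref{lem:sub} now gives the first condition in (\ref{eq:mclt}). In view of (\ref{eq:dec2}), this proves (\ref{eq:main3}) and completes the proof of Theorem \ref{thm:1}. \qed

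\section{Proof of Theorem \ref{thm:2}}\label{sec:4}
In this section $d=2$. Put
$$
L=L_n:=\frac{c_2}2\log n,\qquad\nu:=\frac\theta\bmu,\qquad\hbox{so that }\ \kappa=\frac{2\nu}{c_2}.
$$
Since $g(y,y)=0$, the identity (\ref{eq:id}) can be written as
\begin{equation}\label{eq:id2}
L\sum_yw_n(y)=\sum_{k<n}\frac{w_k(X_k)}{\mu(X_k)}+\sum_yw_n(y)\big(g(X_n,y)+L\big)-M_n.
\end{equation}
By (\ref{eq:g2}) and Burkholder's inequality, for $\ell\ge2$
\begin{equation}\label{eq:burk}
\|M_n\|_\ell\le C\sqrt n\,\max_{k<n}\Big\|\sum_y|w_k(y)|\jp{X_k-y}^{-1}\Big\|_{2\ell}.
\end{equation}

\subsection{Some bounds on the planar range}
For a finite set $A\subset\Z^2$ and $0<\alpha<2$, comparison with a disc gives
\begin{equation}\label{eq:rearr}
\sum_{y\in A}\jp{y-x}^{-\alpha}\le C_\alpha|A|^{1-\alpha/2}.
\end{equation}
For $A=\cR_n$ and $\alpha=1$ we need a sharper bound. Put
$$
H_n(\vep):=\sup_x\sum_{y\in\cR_n,\ |y-x|\le\vep\sqrt n}\jp{y-x}^{-1}.
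$$

\begin{lem}\label{lem:near}
For every $\ell$, all $n\ge2$ and all $\vep\in(0,1]$,
$$
\|R_n\|_\ell\le\frac{Cn}L,\qquad\|H_n(\vep)\|_\ell\le C\Big(\frac{\sqrt{\vep n}}L+n^{1/3}\Big).
$$
For almost all $\om$ the same bounds hold in $L^\ell(P_0^\om)$ for all large $n$.
\end{lem}
\pf We may assume that $n$ is large and that $\ell\ge8$ is an integer. The probability that $S(x)>n^{1/8}$ for some $x\in B_n$ decays faster than any power of $n$, and $R_n,H_n(\vep)\le n+1$. So it suffices to prove the bounds in $L^\ell(P_0^\om)$ when $S\le n^{1/8}$ on $B_n$.

Let $x,y\in\cC\cap B_n$. By the strong Markov property and (a),
$$
P_x^\om(T_y\le n)\le\frac{\sum_{i\le2n}p_i(x,y)}{\sum_{i\le n}p_i(y,y)}\le\frac CL\sum_{i\le2n}p_i(x,y).
$$
Thus $E_x^\om|\cR_n\cap B_n|\le Cn/L$. For a square $Q$ of side $\rho\in[\frac12n^{1/3},\sqrt n]$, the same bound and (a) give
$$
E_x^\om|\cR_n\cap Q\cap B_n|\le\beta_\rho:=CL^{-1}\rho^2\log(4n/\rho^2).
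$$
Ordering the hitting times, as in \cite{LR}, we have for any $A\subset B_n$
$$
E_0^\om|\cR_n\cap A|^\ell\le\ell!\,E_0^\om|\cR_n\cap A|\,\Big(\max_{x\in\cC\cap B_n}E_x^\om|\cR_n\cap A|\Big)^{\ell-1}.
$$
The choice $A=B_n$ gives the bound on $R_n$. Now take $A=Q\cap B_n$ and sum over a tiling by squares of side $\rho$. We get
$$
E_0^\om\max_Q|\cR_n\cap Q|^\ell\le C\beta_\rho^{\ell-1}n/L\le C\beta_\rho^\ell\,n/\rho^2.
$$
So this maximum has $L^\ell$-norm at most $CL^{-1}\rho^2(n/\rho^2)^{1/4}$. An annulus $\rho\le|y-x|<2\rho$ meets a bounded number of the squares. It therefore contributes at most $CL^{-1}\rho^{1/2}n^{1/4}$ to the norm of $H_n(\vep)$. Sum over dyadic $\rho\le\vep\sqrt n$, and note that the points with $|y-x|\le n^{1/3}$ contribute at most $Cn^{1/3}$. \qed

\begin{lem}\label{lem:mid}
Let $w$ be a stationary field with all moments, and let $A$ be a random subset of $\cR_n$. Then, for every $\ell$,
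$$
\Big\|\sum_{y\in A}|w(y)|\,|g(X_n,y)+L|\Big\|_\ell\le Cn\,\big\||A|/n\big\|_{2\ell}^{9/10}.
$$
\end{lem}
\pf Put $G_n(x):=-c_2\log(\jp x/\sqrt n)=\bg(x)+L$. By (\ref{eq:g0}),
\begin{equation}\label{eq:gL}
g(x,y)+L=G_n(x-y)+K(y)+O\big(\Xi(y)\jp{x-y}^{-7/8}\big).
\end{equation}
Hence $|w(y)|^{10}|g(X_n,y)+L|^{10}\le\Xi(y)+C\,G_n(X_n-y)^{20}$. The sum of the right side over $y\in\cR_n$ is at most
$$
\sum_{k\le n}\Xi(X_k)+Cn+C\sum_{k\le n}\frac{|X_n-X_k|}{\sqrt n},
$$
which is $O(n)$ in every $L^\ell$. The claim follows from H\"older's inequality. \qed

\subsection{Proof of Eq. (\ref{eq:slln})}
For a stationary field $w$ with all moments, put $R_n^w:=\sum_{y\in\cR_n}w(y)$. We first show that
\begin{equation}\label{eq:wlln}
\frac LnR_n^w\to\frac{\EE[w(0);\,0\in\cC]}{\bmu}\qquad\bP\hbox{-a.s.}
\end{equation}
We may assume $w\ge0$. Take $w_k=w1_{\cR_k}$ in (\ref{eq:id2}). By H\"older's inequality and (\ref{eq:rearr}) with $\alpha=4/3$,
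$$
\sum_{y\in\cR_k}w(y)\jp{X_k-y}^{-1}\le C\Big(\sum_{j\le n}w(X_j)^4\Big)^{1/4}R_n^{1/4},\qquad k\le n.
$$
So (\ref{eq:burk}) and Lemmas \ref{lem:near} and \ref{lem:mid} give
$$
\Big\|\frac LnR_n^w-\frac1n\sum_{k<n}\frac{w(X_k)}{\mu(X_k)}\Big\|_8\le CL^{-1/4}.
$$
The ergodic theorem and Lemma \ref{lem:sub} yield (\ref{eq:wlln}). The case $w=1$ is the first limit in (\ref{eq:slln}).

For the second limit, fix $j\ge1$ and take $w_k(y)=1_{\{N_k(y)=j\}}$. The left side of (\ref{eq:id2}) is then $LR_{n,j}$. The first term on the right is
$$
\sum_y\frac{1_{\{N_{n-1}(y)\ge j\}}}{\mu(y)}.
$$
It is at most $R_n$, and it differs from $R_n^{1/\mu}$ by at most $1+\sum_{1\le i<j}R_{n,i}$. In (\ref{eq:burk}) we use
$$
\sum_yw_k(y)\jp{X_k-y}^{-1}\le H_n(\vep)+\frac{R_{k,j}}{\vep\sqrt n}.
$$
First take $\vep=1$ and bound $R_{k,j}$ by $R_n$. Lemmas \ref{lem:near} and \ref{lem:mid} then give $\|R_{n,j}\|_\ell\le CnL^{-19/10}$ for all $j$, $\ell$ and $n\ge2$. Insert this improved bound and take $\vep=L^{-1/2}$. The martingale is now $O(nL^{-5/4})$ in $L^\ell$, and the middle term of (\ref{eq:id2}) is $O(nL^{-171/100})$. Hence
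$$
\|LR_{n,j}-R_n^{1/\mu}\|_\ell\le C_j\,nL^{-5/4}.
$$
Take $\ell=32$ and $n_i=\lfloor\exp(i^{1/4})\rfloor$. By the Borel--Cantelli lemma and (\ref{eq:wlln}),
$$
\frac{L^2}nR_{n,j}\to\frac{\EE[\mu(0)^{-1};\,0\in\cC]}{\bmu}\qquad\bP\hbox{-a.s. along }(n_i).
$$
Since $|R_{n+1,j}-R_{n,j}|\le1$ and $n_{i+1}-n_i=O(n_i/\log^3n_i)$, the limit holds along all $n$. Multiplying by $4/c_2^2=4\pi^2D^2\bmu^2$ finishes the proof. \qed

\subsection{Proof of Eq. (\ref{eq:main2})}
Take $w_k=1_{\cR_k}$ in (\ref{eq:id2}). The proof has three steps.

\medskip
\noindent{\sc The drift}: Apply (\ref{eq:var}) to $v=1_\cC-\nu\mu$. It shows that $\sum_{k<n}\mu(X_k)^{-1}-\nu n$ has mean square $O(n\log n)$. This sum has bounded increments, so Chebyshev's inequality along the squares shows that it is $O(n^{9/10})$ almost surely. By (\ref{eq:Xi}) and (\ref{eq:rearr}), the error terms in (\ref{eq:gL}) add up over $y\in\cR_n$ to at most $\Xi n^{11/16}$. Using (\ref{eq:wlln}) with $w=K$, we obtain $\bP$-a.s.
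\begin{equation}\label{eq:J}
\frac{L^2}n\Big(R_n-\frac{\nu n}L\Big)=\nu\bar K+J_n+o(1),\qquad J_n:=\frac Ln\Big(\sum_{y\in\cR_n}G_n(X_n-y)-M_n\Big).
\end{equation}
From now on $\om$ is fixed outside a null set, and probabilities refer to $P_0^\om$.

\medskip
\noindent{\sc Smoothing}: Let $\bg_\vep=\bg*\varphi_\vep$ for $0<\vep\le1$. This function is smooth, equals $\bg$ for $|x|\ge\vep$, and satisfies $|\nabla\bg_\vep|\le|\nabla\bg|$. Its Laplacian on $\R^2$ is $-2\pi c_2\varphi_\vep$. For $t\in[0,1]$ put
$$
Z^n_t:=\frac{X_{\lfloor nt\rfloor}}{\sqrt n},\qquad Y^n_t:=\frac{Y(X_{\lfloor nt\rfloor})}{\sqrt n},\qquad\rho^n_t:=\frac LnR_{\lfloor nt\rfloor},
$$
where the measure $\rmd\rho^n$ has an atom $L/n$ at $0$. Define
$$
V^n_t:=\int_{[0,t]}\nabla\bg_\vep(Z^n_t-Z^n_s)\,\rmd\rho^n_s,\qquad
J_n^\vep:=\int_{[0,1]}\bg_\vep(Z^n_1-Z^n_s)\,\rmd\rho^n_s-\int_0^1V^n_{t-}\cdot\rmd Y^n_t.
$$
We compare $J_n$ and $J_n^\vep$ term by term. If $\vep\sqrt n\ge1$, then
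$$
|G_n(x)-\bg_\vep(x/\sqrt n)|\le C\vep\sqrt n\,\jp x^{-1}1_{\{|x|\le\vep\sqrt n\}}.
$$
So the first terms differ by at most $CLn^{-1/2}H_n(\vep)$. Next, (\ref{eq:g1}) and (\ref{eq:rearr}) with $\alpha=5/4$ give, for $k<n$,
$$
M_{k+1}-M_k=\big(Y(X_{k+1})-Y(X_k)\big)\cdot\sum_{y\in\cR_k}\nabla\bg(X_k-y)+O\big(\Xi(X_k)n^{3/8}\big).
$$
Note that $\nabla\bg(x)=n^{-1/2}\nabla\bg(x/\sqrt n)$. So the second terms differ by the final value of a martingale whose predictable quadratic variation is at most
$$
\frac{L^2}n\big(H_n(\vep)+n^{3/8}\big)^2\cdot\frac1n\sum_{k<n}\Xi(X_k)^2.
$$
The last average converges almost surely to a finite constant. By the quenched part of Lemma \ref{lem:near} and Lenglart's inequality,
\begin{equation}\label{eq:smooth}
\lim_{\vep\to0}\limsup_{n\to\infty}P_0^\om(|J_n-J_n^\vep|>\delta)=0\quad\hbox{for every }\delta>0.
\end{equation}

\medskip
\noindent{\sc The limit}: Let $Z=\sqrt D\,W$. By the invariance principle, (c) and (\ref{eq:wlln}), the triple $(Z^n,Y^n,\rho^n)$ converges in law to $(Z,Z,(\nu t)_{t\le1})$, uniformly on $[0,1]$. Since $\bg_\vep$ is smooth, the process $V^n$ and the first term of $J_n^\vep$ converge jointly with it. The processes $Y^n$ are martingales, and $\sup_nE_0^\om|Y_1^n|^2<\infty$ by (a) and (c). For such integrators, joint convergence in law of integrand and integrator implies joint convergence of the stochastic integrals \cite[Theorem 2.2]{KP}. Hence $J_n^\vep\Rightarrow J^\vep$, where
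$$
J^\vep:=\nu\int_0^1\bg_\vep(Z_1-Z_s)\,\rmd s-\nu\int_0^1\Big(\int_0^t\nabla\bg_\vep(Z_t-Z_s)\,\rmd s\Big)\cdot\rmd Z_t.
$$
The stochastic integral has mean zero, and $E\log|Z_s|^2=\log(2Ds)-\gamma_{\rm E}$. So, as $\vep\to0$,
$$
EJ^\vep\to-\nu c_2\int_0^1E\log|Z_s|\,\rmd s=\frac{\nu c_2}2\big(1+\gamma_{\rm E}-\log(2D)\big).
$$
On the other hand, apply It\^o's formula to $t\mapsto\bg_\vep(Z_t-Z_s)$ on $[s,1]$ and integrate in $s$. This gives
$$
J^\vep=\nu\bg_\vep(0)-\pi\nu c_2\iint_{0\le s<t\le1}\varphi_{\vep/\sqrt D}(W_t-W_s)\,\rmd s\,\rmd t.
$$
By (\ref{eq:Lambda}), $J^\vep-EJ^\vep\to-\pi\nu c_2\Lambda$ in $L^2$. Combining these limits with (\ref{eq:J}) and (\ref{eq:smooth}), we get
$$
\frac{L^2}n\Big(R_n-\frac{\nu n}L\Big)\Rightarrow\frac{\nu c_2}2\Big(\frac{2\bar K}{c_2}+1+\gamma_{\rm E}-\log(2D)-2\pi\Lambda\Big)=\frac{\nu c_2}2\,(b-2\pi\Lambda).
$$
Multiplying by $4/c_2^2$ gives (\ref{eq:main2}) and completes the proof of Theorem \ref{thm:2}. \qed

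\end{document}
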